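\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsfonts}
\usepackage{enumerate}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\He}{\mathbb H}
\newcommand{\G}{\mathbb G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\ad}{\operatorname{ad}}

\title[Unique continuation and Chernoff's theorem in step three]
{Failure of strong unique continuation\\ and of the local Chernoff theorem\\ on stratified groups of step three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We exhibit a stratified group of step three on which the sublaplacian has, for every eigenvalue, a nonzero eigenfunction vanishing to infinite order at a point. The step cannot be lowered. As an application, we show that for every $p\neq 2$ the $L^p$ analogue of Chernoff's theorem fails on a complete real analytic sub-Riemannian manifold of step three.
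\end{abstract}

\maketitle

\section{Introduction}

When is a smooth function determined by its Taylor series at one point? On the line the answer is the Denjoy--Carleman theorem, from which Ingham derived his uncertainty principle. In several variables Chernoff found that it suffices to control the iterates of the Laplacian. Let us call a smooth function \emph{flat} at a point if all its partial derivatives, including the one of order zero, vanish there.

\begin{thm}[Chernoff \cite{C}]\label{chernoff}
Suppose that $f\in C^\infty(\R^n)$, that $\Delta^mf\in L^2(\R^n)$ for every $m\geq0$, and that $\sum_{m\geq1}\|\Delta^mf\|_2^{-1/2m}=\infty$. If $f$ is flat at some point, then $f=0$.
\end{thm}

Versions of this theorem have been obtained on Riemannian symmetric spaces \cite{BPR} and on compact Lie groups \cite{BP}. The case of the Heisenberg group $\He^n$ was taken up in \cite{BGST} and \cite{GT}. The second of these papers treats the full Laplacian $\Delta_\He$.

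\begin{thm}[Ganguly--Thangavelu \cite{GT}]
Suppose that $f\in C^\infty(\He^n)$, that $\Delta_\He^mf\in L^2(\He^n)$ for every $m\geq 0$, and that $\sum_{m\geq1}\|\Delta_\He^mf\|_2^{-1/2m}=\infty$. If $f$ is zero on some nonempty open set, then $f=0$.
\end{thm}

Ganguly and Thangavelu ask whether a single point can take the place of the open set, and they raise the same question for the sublaplacian. The present paper is about how far such a principle can extend. Let $\cL$ be a sublaplacian on a stratified group $G$. By the \emph{local Chernoff theorem} we mean the following assertion: if $\Omega\subset G$ is open and connected, $f\in C^\infty(\Omega)$ is flat at a point, and
\begin{equation}\label{carleman}
\sum_{m=1}^\infty\|\cL^mf\|_{L^2(\Omega)}^{-\frac1{2m}}=\infty,
\end{equation}
then $f=0$. Every eigenfunction of $\cL$ satisfies (\ref{carleman}) on relatively compact subsets of its domain. The assertion therefore contains the \emph{strong unique continuation property}: for each $\lambda\in\C$, a solution of $\cL u=\lambda u$ on a connected open set which is flat at a point is zero. The corresponding statement for open sets is classical.

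\begin{thm}[Bony \cite{Bo}]\label{bony}
Let $\cL$ be a sublaplacian on a stratified group. A solution of $\cL u=\lambda u$ on a connected open set which is zero on a nonempty open subset is identically zero.
\end{thm}

On the Heisenberg group, and more generally on M\'etivier groups \cite{Me}, solutions are real analytic and strong unique continuation is automatic. On other groups they need not be analytic \cite{BG,He,Ch}. Garofalo and Lanconelli \cite{GL} and Garofalo and Rotz \cite{GR} approached the problem through a frequency function of Almgren type, and proved strong unique continuation under additional hypotheses on the solution. Bahouri \cite{Ba} showed that unique continuation can be destroyed by adding a smooth potential. As Garofalo points out in \cite{Ga}, her examples leave the case of harmonic functions undecided, and he lists the local boundedness of their frequency as a fundamental open problem.

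We show that strong unique continuation fails as soon as the step is three. Write the points of $\R^{10}$ as $g=(x,s,w,y)$, with $x\in\R$ and $s,w,y\in\R^3$, and put
\begin{equation}\label{operator}
\cL_\G=-\frac{\partial^2}{\partial x^2}-\sum_{j=1}^3\Big(\frac{\partial}{\partial s_j}+x\frac{\partial}{\partial w_j}+x^2\frac{\partial}{\partial y_j}\Big)^2 .
\end{equation}
This is the sublaplacian of a stratified group $\G$ of step three with four generators, see Subsection 2.2. A homogeneous norm on $\G$ is given by $|g|=\max(|x|,|s|,|w|^{1/2},|y|^{1/3})$.

\begin{thm}\label{main}
Let $\lambda\in\C$ and $\kappa>3$. There is a function $u\in C^\infty(\G)$, not identically zero, such that
\begin{enumerate}[\rm(a)]
\item $\cL_\G u=\lambda u$ on all of $\G$;
\item $u$ is flat at the origin, and in fact at every point $(0,s,0,0)$;
\item $|u(g)|\leq C\exp(C|s|^\kappa)$ for all $g\in\G$.
\end{enumerate}
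For real $\lambda$ we can take $u$ real. If $\lambda=0$ and $0<a<3$, we can also arrange that $|u(g)|\leq C\exp(-|g|^{-a})$ for $0<|g|\leq1$.
\end{thm}

By Theorem \ref{bony}, $u$ is not zero on any open set. Hence the local Chernoff theorem is false on every bounded connected neighbourhood of the origin in $\G$. Since a bounded frequency implies the doubling property \cite{GR}, we also obtain a harmonic function whose frequency is not locally bounded.

No such example exists in lower step, so the threshold is exact.

\begin{thm}\label{threshold}
Let $G$ be a stratified group.
\begin{enumerate}[\rm(a)]
\item If $\G$ is a graded quotient of $G$, then strong unique continuation fails for every sublaplacian on $G$ and every $\lambda\in\C$. This applies to all free nilpotent groups of step $r\geq3$ with at least four generators.
\item If $G$ has step at most two, then every sublaplacian on $G$ has the strong unique continuation property.
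\end{enumerate}
In particular, the property holds on all stratified groups of step $r$ if and only if $r\leq2$.
\end{thm}

The functions in Theorem \ref{main} grow at infinity. A change of metric and measure absorbs this growth and gives counterexamples to Chernoff's theorem in its global form, with $L^p$ norms.

\begin{thm}\label{Lp}
Let $1\leq p\leq\infty$ and $p\neq2$. On $\R^{10}$ there are a complete real analytic sub-Riemannian metric of step three and a positive real analytic density $\omega$ with the following property. The associated sublaplacian $\widetilde\cL$ has a nonzero smooth eigenfunction $v\in L^p(\omega)$ which is flat at the origin and satisfies $\widetilde\cL v=v$. In particular $\sum_{m\geq1}\|\widetilde\cL^mv\|_{L^p(\omega)}^{-1/2m}=\infty$.
\end{thm}

We do not obtain a counterexample for the global $L^2$ norm, see Remark \ref{open}.

Let us describe the proof of Theorem \ref{main}. The usual way to construct non-analytic solutions, as in Baouendi--Goulaouic \cite{BG} and Christ \cite{Ch}, is to superpose the dilates of one separated solution. Flatness then becomes a moment problem in the dilation parameter. For the solutions used here that problem is determinate, so it produces nothing (Remark \ref{ray}). We use instead a family depending on two parameters $(\tau,M)$, built from the Airy function. After averaging over $O(3)$, all its Taylor coefficients are combinations of the monomials $\tau^nM^i$ with $n\equiv0$ or $4$ modulo $6$. The main point is that the moment problem for these monomials is indeterminate on a sufficiently wide cone, although it is determinate on each dilation orbit in the cone. We prove this by bounding a point evaluation, as in M.~Riesz's treatment of the classical moment problem \cite{Ak}. The bound comes from a Phragm\'en--Lindel\"of argument which improves its own hypothesis, an idea related to H\"ormander's work \cite{Ho2}.

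The paper is arranged as follows. Section 2 introduces the group $\G$ and the family of eigenfunctions. Section 3 treats the moment problem. Theorem \ref{main}, Theorem \ref{threshold}(a) and Theorem \ref{Lp} are proved in Section 4. Section 5, which is independent of the construction, contains the proof of Theorem \ref{threshold}(b).

\section{Preliminaries on stratified groups}

General references for this section are \cite{BLU} and \cite{Fo}. The letter $C$ denotes constants which may change from one occurrence to the next.

\subsection{Sublaplacians}
A simply connected Lie group $G$ is \emph{stratified of step $r$} if its Lie algebra decomposes as $V_1\oplus\dots\oplus V_r$, with $V_r\neq0$, $[V_1,V_j]=V_{j+1}$ for $j<r$, and $[V_1,V_r]=0$. We write $0$ for the identity. A \emph{sublaplacian} is an operator $\cL=-\sum_jX_j^2$, where the left invariant vector fields $X_j$ form a basis of $V_1$. It is essentially self-adjoint on $C_c^\infty(G)$, and its spectrum is $[0,\infty)$. Let $B(g,h)$ denote the Carnot--Carath\'eodory balls and put $B(h)=B(0,h)$.

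The following standard facts are needed only in Section 5.
\begin{enumerate}[(P1)]
\item Solutions of $\cL v=\lambda v$ are smooth \cite{Ho1}. If $D$ is left invariant and homogeneous of degree $m$, and $\cL v=0$ on $B(g,h)$, then $|Dv(g)|\leq C_Dh^{-m}\sup_{B(g,h)}|v|$.
\item There is an $N$ such that $\|f\|_\infty\leq C\|(1+\cL)^Nf\|_2$ \cite{Fo}.
\item If $f\in L^2(G)$ is zero on $B(h)$, then $\cos(t\sqrt\cL)f$ is zero on $B(h-|t|)$ for $|t|<h$ \cite{Mel}.
\item If $\Psi$ is a Schwartz function on $[0,\infty)$, then $\Psi(\cL)$ is right convolution with a Schwartz function on $G$ \cite{Hu}.
\end{enumerate}

\subsection{A group of step three}
Let $\G$ be $\R\times\R^3\times\R^3\times\R^3$ with the product
$$(x,s,w,y)(x',s',w',y')=(x+x',\,s+s',\,w+w'+xs',\,y+y'+2xw'+x^2s').$$
Lebesgue measure $dg$ is a Haar measure, and the dilations $\delta_rg=(rx,rs,r^2w,r^3y)$ are automorphisms. The vector fields
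$$X_0=\partial_x,\qquad X_j=\partial_{s_j}+x\partial_{w_j}+x^2\partial_{y_j},\quad j=1,2,3,$$
are left invariant, and
$$W_j=[X_0,X_j]=\partial_{w_j}+2x\partial_{y_j},\qquad Y_j=[X_0,W_j]=2\partial_{y_j}.$$
The nine fields $X_j,W_j,Y_j$, $j=1,2,3$, span an abelian ideal $\mathfrak a$, and the $Y_j$ are central. Thus $\G$ is stratified of step three, and $\cL_\G=-\sum_{j=0}^3X_j^2$ is the operator (\ref{operator}).

\subsection{A family of eigenfunctions}
We start from an ordinary differential equation that has a decaying solution with gaps in its Taylor series. The coefficient $3$ below is one of the exceptional values that occur in the work of Gilioli and Treves \cite{GiT}.

\begin{lem}\label{airy}
There is an entire function $\phi$ such that
$$\phi''(z)=(z^4+3z)\phi(z),\qquad\phi(0)=1,\qquad|\phi(z)|\leq Ce^{C|z|^3}.$$
Its restriction to $\R$ is a Schwartz function, and $\phi^{(n)}(0)=0$ whenever $n\equiv2\pmod 3$.
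\end{lem}

\begin{proof}
Let $c=2^{-1/3}$, $A(z)=\Ai(c^2z^2)$ and $B(z)=\Ai'(c^2z^2)$. Airy's equation gives $cA'=zB$ and $B'=cz^3A$. For $\phi_0=B+czA$ we find $\phi_0'=z^2\phi_0+cA$, and hence
$$\phi_0''=2z\phi_0+z^2(z^2\phi_0+cA)+zB=(z^4+3z)\phi_0 .$$
Since $\phi_0(0)=\Ai'(0)\neq0$, we may put $\phi=\phi_0/\phi_0(0)$. The growth bound and the decay on $\R$ follow from the corresponding properties of the Airy function.

The Taylor coefficients of $\phi$ satisfy $(n+2)(n+1)a_{n+2}=a_{n-4}+3a_{n-1}$, where $a_n=0$ for $n<0$. Thus $a_2=0$, and by induction $a_n=0$ for all $n\equiv2\pmod3$.
\end{proof}

Fix $\lambda\in\C$. For $\tau\in\R\setminus\{0\}$ and $M>0$ define $\eta,\mu\in\R^3$ and $\xi\in\C^3$ by
$$\eta=(\tau^3,0,0),\qquad\mu=(0,\sqrt M,0),\qquad\xi=\Big(-\frac M{2\tau^3},\ \frac{3\tau^3}{2\sqrt M},\ \xi_3\Big),$$
where $\xi_3$ is chosen so that $\xi\cdot\xi=\lambda$. The dot denotes the complex bilinear scalar product. The six scalar products of these vectors are
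\begin{equation}\label{gram}
\begin{aligned}
\eta\cdot\eta&=\tau^6,&\quad\eta\cdot\mu&=0,&\quad\mu\cdot\mu&=M,\\
\eta\cdot\xi&=-\tfrac12M,&\quad\mu\cdot\xi&=\tfrac32\tau^3,&\quad\xi\cdot\xi&=\lambda.
\end{aligned}
\end{equation}
They are polynomials in $\tau^3$ and $M$, although $\xi$ itself is not. With $d\sigma$ the normalised Haar measure on $O(3)$, put
\begin{equation}\label{mode}
e_{\tau,M}(g)=\phi(\tau x)\int_{O(3)}e^{i(\sigma\xi\cdot s+\sigma\mu\cdot w+\sigma\eta\cdot y)}\,d\sigma,\qquad
E_{\tau,M}=\tfrac12(e_{\tau,M}+e_{-\tau,M}).
\end{equation}
The integral does not depend on the sign of $\xi_3$, so these functions depend continuously on $(\tau,M)$. We also need the function
$$J_\lambda(g)=\int_{O(3)}e^{i\sigma\xi^0\cdot s}\,d\sigma,\qquad\xi^0=(\sqrt\lambda,0,0).$$
It depends only on $s$, and satisfies $\cL_\G J_\lambda=\lambda J_\lambda$ and $J_\lambda(0)=1$.

Finally, let
$$\cP=\operatorname{span}\{\tau^nM^i:\ n,i\geq0,\ n\equiv0\text{ or }4\ (\mathrm{mod}\ 6)\},$$
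and for $K\geq1$ consider the truncated cone
$$\Gamma_K=\{(\tau,M)\in(0,\infty)^2:\ \tau\geq K^{-1},\ K^{-1}\leq M/\tau^4\leq K\}.$$

\begin{prop}\label{modes}
The functions $E_{\tau,M}$ have the following properties.
\begin{enumerate}[\rm(a)]
\item $\cL_\G E_{\tau,M}=\lambda E_{\tau,M}$.
\item For every multi-index $\alpha$ there is an $F_\alpha\in\cP$ such that
$$\partial^\alpha E_{\tau,M}(0)=F_\alpha(\tau,M),\qquad F_\alpha(0,0)=\partial^\alpha J_\lambda(0).$$
\item For $(\tau,M)\in\Gamma_K$, real $x,w,y$ and $s\in\C^3$ we have
$$|\partial^\alpha E_{\tau,M}(x,s,w,y)|\leq C_\alpha\,\tau^{3|\alpha|}e^{C\tau|s|},$$
with constants depending on $K$ and $\lambda$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) On the integrand in (\ref{mode}), the operator $-\sum_{j=1}^3X_j^2$ acts as multiplication by
$$(\xi+x\mu+x^2\eta)\cdot(\xi+x\mu+x^2\eta)=\lambda+3\tau^3x+\tau^6x^4,$$
where we have used (\ref{gram}). By Lemma \ref{airy}, $\partial_x^2\phi(\tau x)=(\tau^6x^4+3\tau^3x)\phi(\tau x)$. This proves (a).

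(b) Write $\partial^\alpha=\partial_x^n\partial^{\alpha'}$, where $\partial^{\alpha'}$ acts in $(s,w,y)$. Then
$$\partial^\alpha e_{\tau,M}(0)=\phi^{(n)}(0)\,\tau^n\,Q_{\alpha'}(\xi,\mu,\eta),$$
where $Q_{\alpha'}$ is the average of a monomial over $O(3)$, and so is an $O(3)$-invariant polynomial in three vectors. By the first fundamental theorem of invariant theory \cite{We}, $Q_{\alpha'}$ is a polynomial in their six scalar products. This polynomial identity persists for complex vectors.

By (\ref{gram}) and Lemma \ref{airy}, $\partial^\alpha e_{\tau,M}(0)$ is therefore a polynomial in $(\tau,M)$ containing only powers $\tau^k$ with $k\equiv0$ or $1\pmod3$. Its even part in $\tau$ belongs to $\cP$, and we call it $F_\alpha$.

If $n>0$, then $F_\alpha(0,0)=0=\partial^\alpha J_\lambda(0)$. If $n=0$, note that at $\tau=M=0$ the right-hand sides in (\ref{gram}) are the scalar products of $(\xi^0,0,0)$. Hence $F_\alpha(0,0)=Q_{\alpha'}(\xi^0,0,0)=\partial^\alpha J_\lambda(0)$.

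(c) On $\Gamma_K$ we have $|\xi|\leq C\tau$, $|\mu|\leq C\tau^2$ and $|\eta|=\tau^3$. The vectors $\mu,\eta$ are real, and all derivatives of $\phi$ are bounded on $\R$.
\end{proof}

\section{An indeterminate moment problem in two variables}

The aim of this section is to represent evaluation at $(0,0)$, as a functional on $\cP$, by a rapidly decreasing measure on $\Gamma_K$.

\subsection{Two inequalities in one variable}
For $\gamma>0$ and $t>0$ put $\Psi_\gamma(t)=t^\gamma+t^{-\gamma}$. Given $0<\gamma<\frac12$ and $\Lambda>0$, let $c_\gamma=\cos\pi\gamma>0$ and
$$h_{\gamma,\Lambda}(z)=\exp\Big(-\frac\Lambda{c_\gamma}\big((-z)^\gamma+(-z)^{-\gamma}\big)\Big),\qquad z\in\C\setminus[0,\infty).$$
Here and below we use principal branches. This function has continuous boundary values on each side of the cut. Since $|\arg(-z)|\leq\pi$, we have
\begin{equation}\label{hbounds}
e^{-\Lambda\Psi_\gamma(|z|)/c_\gamma}\leq|h_{\gamma,\Lambda}(z)|\leq e^{-\Lambda\Psi_\gamma(|z|)} .
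\end{equation}

\begin{lem}\label{slit}
Let $0<\gamma<\frac12$ and $\Lambda>0$. Every polynomial $p$ satisfies
$$\max_{|z|\leq1}|p(z)|\leq e^{2\Lambda/c_\gamma}\,\sup_{t>0}|p(t)|e^{-\Lambda\Psi_\gamma(t)} .$$
\end{lem}

\begin{proof}
The function $ph_{\gamma,\Lambda}$ is holomorphic on the slit plane and tends to zero at $0$ and at $\infty$. By the maximum principle and (\ref{hbounds}), its modulus is at most the supremum on the right. Now use the lower bound in (\ref{hbounds}) on the circle $|z|=1$.
\end{proof}

For even polynomials in $\tau$, Lemma \ref{slit} allows the weights $\Psi_\beta(\tau)$ with $\beta<1$, which is not enough for us. The gaps in $\cP$ raise this limit to $\frac32$.

\begin{lem}\label{gaps}
Let $0<\beta<\frac32$. There is a constant $A$ such that, for every $\Lambda\geq1$ and every polynomial $f(\tau)=\sum a_n\tau^n$ containing only exponents $n\equiv0$ or $4\pmod6$,
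$$\max_{|\tau|\leq1}|f(\tau)|\leq e^{A\Lambda}\,\sup_{t>0}|f(t)|e^{-\Lambda\Psi_\beta(t)} .$$
\end{lem}

\begin{proof}
Denote the supremum by $S$. The constants in this proof depend only on $\beta$. Let $h=h_{\beta/3,\,2\Lambda}$, and define
$$H(z)=z^{-1/6}f(z^{1/3})\,h(z),\qquad z\in\C\setminus\R .$$
Let $H_+$ and $H_-$ be the boundary values of $H$ on $\R$ from above and from below. We claim that
\begin{equation}\label{jump}
|H_+(\pm t^3)-H_-(\pm t^3)|\leq2S\,t^{-1/2}e^{-\Lambda\Psi_\beta(t)},\qquad t>0 .
\end{equation}
At the point $t^3$ this follows from (\ref{hbounds}), applied to $H_+$ and $H_-$ separately. At the point $-t^3$ the function $h$ is holomorphic, and
$$H_+(-t^3)-H_-(-t^3)=t^{-1/2}h(-t^3)\sum_na_nt^n\cdot2i\sin\Big(\frac{\pi n}3-\frac\pi6\Big).$$
The sine equals $-\frac12$ both for $n\equiv0$ and for $n\equiv4\pmod6$. So the jump equals $-it^{-1/2}h(-t^3)f(t)$, and (\ref{jump}) follows.

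The function $H$ decays faster than any power at $0$ and at $\infty$. Cauchy's formula in the two half planes gives
$$H(z)=\frac1{2\pi i}\int_\R\frac{H_+(\zeta)-H_-(\zeta)}{\zeta-z}\,d\zeta .$$
For purely imaginary $z$ we have $|\zeta-z|\geq|\zeta|$. Hence (\ref{jump}) and $\Lambda\geq1$ yield
$$|H(z)|\leq CS\int_0^\infty t^{-3/2}e^{-\Psi_\beta(t)}\,dt\leq CS .$$
Taking $z=\pm ir^3$ and using the lower bound in (\ref{hbounds}), we obtain
\begin{equation}\label{rays}
|f(e^{\pm i\pi/6}r)|\leq CS\,r^{1/2}e^{C\Lambda\Psi_\beta(r)},\qquad r>0 .
\end{equation}

Now write $f(\tau)=f_0(\tau^6)+\tau^4f_1(\tau^6)$ with polynomials $f_0$ and $f_1$. Then
$$f(e^{\pm i\pi/6}r)=f_0(-r^6)+e^{\pm2\pi i/3}r^4f_1(-r^6).$$
We solve these two equations for $f_0(-r^6)$ and $f_1(-r^6)$, use (\ref{rays}), and absorb the powers of $r$ into the exponential. This gives
$$|f_j(-t)|\leq CS\,e^{C\Lambda\Psi_{\beta/6}(t)},\qquad t>0,\quad j=0,1 .$$
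By Lemma \ref{slit} with $\gamma=\beta/6$, both $f_0$ and $f_1$ are bounded by $CSe^{C\Lambda}$ on the unit disc. As $\Lambda\geq1$, the lemma follows.
\end{proof}

\subsection{The representing measure}
The two lemmas use values on the whole positive half line, whereas the eigenfunctions are under control only on a cone $\Gamma_K$. The next proposition closes this gap. Outside the cone we estimate a polynomial by the very quantity that we are trying to bound, and we recover that quantity with a factor smaller than one.

\begin{prop}\label{key}
Let $1<b<\frac32$. There are constants $K\geq1$ and $C$ such that
$$|F(0,0)|\leq C\sup_{(\tau,M)\in\Gamma_K}|F(\tau,M)|e^{-\tau^b}\qquad\text{for all }F\in\cP .$$
\end{prop}

\begin{proof}
Fix $\beta$ with $b<\beta<\frac32$, and put $\Phi(t,m)=\Psi_\beta(t)+\Psi_{\beta/4}(m)$ for $t,m>0$. Apply Lemma \ref{gaps} in the first variable, and then Lemma \ref{slit} with $\gamma=\beta/4$ in the second. We obtain a constant $A>0$ such that
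\begin{equation}\label{tensor}
\max_{|\tau|\leq1,\,|M|\leq1}|F(\tau,M)|\leq e^{A\Lambda}\sup_{t,m>0}|F(t,m)|e^{-\Lambda\Phi(t,m)}
\end{equation}
for all $F\in\cP$ and $\Lambda\geq1$.

On $\C^2$ let $\varrho(\tau,M)=\max(1,|\tau|,|M|^{1/4})$, and consider the set
$$\mathcal K=\{(t,m)\in(0,\infty)^2:\ \Phi(t,m)\leq2A\,\varrho(t,m)^b\}.$$
Since $\Phi\geq\varrho^\beta$ and $\beta>b$, the function $\varrho$ is bounded on $\mathcal K$. Therefore $\Phi$ is bounded there too, and $\mathcal K$ is a compact subset of $(0,\infty)^2$. Choose $K\geq1$ so large that $\mathcal K\subset\Gamma_K$ and $t\leq K$ on $\mathcal K$. Put $T=2AK^b$.

Given $F\in\cP$, let
$$N=\sup_{\C^2}|F|e^{-T\varrho^b},\qquad S=\sup_{\Gamma_K}|F|e^{-\tau^b}.$$
The number $N$ is finite because $F$ is a polynomial. Let $R\geq1$. We apply (\ref{tensor}) with $\Lambda=(KR)^b$ to the polynomial $F(R\tau,R^4M)$, which belongs to $\cP$. There are two cases.

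If $(t,m)\in\mathcal K$, then $(Rt,R^4m)\in\Gamma_K$ and $Rt\leq KR$. Hence
$$|F(Rt,R^4m)|\leq Se^{\Lambda}\leq Se^{\Lambda\Phi(t,m)} .$$
If $(t,m)\notin\mathcal K$, we use $\varrho(Rt,R^4m)\leq R\varrho(t,m)$ and $TR^b=2A\Lambda$ to get
$$|F(Rt,R^4m)|\leq Ne^{2A\Lambda\varrho(t,m)^b}\leq Ne^{\Lambda\Phi(t,m)} .$$
Since $A\Lambda=TR^b/2$, the inequality (\ref{tensor}) now gives
$$\max_{\varrho\leq R}|F|\leq e^{TR^b/2}\max(N,S),\qquad R\geq1 .$$
At any point of $\C^2$ we may take $R$ equal to the value of $\varrho$ there. It follows that
$$N\leq e^{-T/2}\max(N,S).$$
This forces $N\leq S$, and so $|F(0,0)|\leq e^TN\leq e^TS$.
\end{proof}

\begin{thm}\label{measure}
Let $1<b<\frac32$. There are $K\geq1$ and a complex Borel measure $\nu$ on $\Gamma_K$ such that
$$\int_{\Gamma_K}e^{\tau^b}\,d|\nu|<\infty\qquad\text{and}\qquad\int_{\Gamma_K}F\,d\nu=F(0,0)\quad\text{for all }F\in\cP .$$
\end{thm}

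\begin{proof}
Take $K$ from Proposition \ref{key}. The functions $Fe^{-\tau^b}$, $F\in\cP$, form a subspace of $C_0(\Gamma_K)$, on which $Fe^{-\tau^b}\mapsto F(0,0)$ is a bounded linear functional. By the Hahn--Banach and Riesz representation theorems, it is given by a finite measure $\nu_0$. Put $d\nu=e^{-\tau^b}d\nu_0$.
\end{proof}

\begin{rem}\label{ray}
No such measure can be carried by a single dilation orbit $M=\theta\tau^4$, $\theta>0$. On an orbit, $\cP$ contains multiples of all the powers $\tau^{4+2j}$, $j\geq0$. The measure $\tau^4d\nu$ would then have vanishing even moments. Its cosine transform, which is entire, would be zero. Thus $\nu=0$, contradicting $\int d\nu=1$. The second parameter is therefore essential to the construction.
\end{rem}

\section{Flat eigenfunctions in step three}

\subsection{Proof of Theorem \ref{main}}
Choose $b\in(1,\frac32)$ so close to $\frac32$ that $b'=b/(b-1)\leq\kappa$. Let $K$ and $\nu$ be as in Theorem \ref{measure}, and define
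$$u=J_\lambda-\int_{\Gamma_K}E_{\tau,M}\,d\nu(\tau,M).$$
Since $b>1$, Proposition \ref{modes}(c) allows us to differentiate under the integral sign any number of times. Hence $u$ is smooth on $\G$, and $\cL_\G u=\lambda u$ by Proposition \ref{modes}(a). The inequality $C\tau|s|\leq\tau^b+C'|s|^{b'}$ gives the growth bound (c).

By Proposition \ref{modes}(b) and Theorem \ref{measure},
$$\partial^\alpha u(0)=F_\alpha(0,0)-\int_{\Gamma_K}F_\alpha\,d\nu=0$$
for every $\alpha$. So $u$ is flat at the origin. Each function $s\mapsto\partial^\alpha u(0,s,0,0)$ is entire, again by Proposition \ref{modes}(c), and has zero Taylor series. This proves (b).

To see that $u$ is not zero, restrict it to the $x$-axis:
$$u(x,0,0,0)=1-\frac12\int_{\Gamma_K}\big(\phi(\tau x)+\phi(-\tau x)\big)\,d\nu(\tau,M).$$
As $\tau\geq K^{-1}$ on $\Gamma_K$ and $\phi$ is a Schwartz function, this tends to $1$ when $|x|\to\infty$. In particular $\operatorname{Re}u\not\equiv0$, so for real $\lambda$ we may replace $u$ by its real part.

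It remains to estimate the rate of vanishing when $\lambda=0$. In this case $J_\lambda=1$. Let $|g|=1$ and $(\tau,M)\in\Gamma_K$. By (\ref{mode}) and Lemma \ref{airy}, $\Theta(r)=E_{\tau,M}(\delta_rg)$ extends to an entire function of $r$ with $|\Theta(r)|\leq C\exp(C|\tau r|^3)$. By Cauchy's inequalities its Taylor coefficients satisfy
$$|\Theta_n|\leq C_0(C_0\tau)^nn^{-n/3},$$
with $C_0$ independent of $g$, $\tau$ and $M$. We claim that, for $0\leq r\leq1$ and $k\geq1$,
\begin{equation}\label{remainder}
\Big|\Theta(r)-\sum_{n<k}\Theta_nr^n\Big|\leq C^{k+1}e^{C\tau}(\tau r)^kk^{-k/3}.
\end{equation}
Put $z=C_0\tau r$. If $z\leq\frac12k^{1/3}$, we sum the tail of the series. If $z>\frac12k^{1/3}$, then $z^nn^{-n/3}\leq(2e)^kz^kk^{-k/3}$ for $0\leq n\leq k$. This bounds the partial sum, and its case $n=0$, together with $|\Theta(r)|\leq Ce^{C\tau}$, bounds $\Theta(r)$. So (\ref{remainder}) holds in both cases.

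Each $\Theta_n$ is a linear combination of derivatives of $E_{\tau,M}$ at the origin. Hence $\int\Theta_0\,d\nu=1$ and $\int\Theta_n\,d\nu=0$ for $n\geq1$. Also $\tau^ke^{C\tau}\leq C^{k+1}k^{k/b}e^{\tau^b}$. Integrating (\ref{remainder}) against $|\nu|$, we obtain
$$|u(\delta_rg)|\leq C_1\big(C_1r\,k^{1/a_b}\big)^k,\qquad\text{where }\ \frac1{a_b}=\frac1b-\frac13 .$$
For small $r$, take $k$ to be the integer part of $(eC_1r)^{-a_b}$. This gives $|u(\delta_rg)|\leq C\exp(-cr^{-a_b})$ with $c>0$. Since $a_b\to3$ as $b\to\frac32$, we can choose $b$ so that $a_b>a$. The proof is complete. \qed

\subsection{Proof of Theorem \ref{threshold}(a)}
Let $\pi:G\to\G$ be a surjective homomorphism respecting the stratifications, and let $\cL=-\sum_iZ_i^2$ be a sublaplacian on $G$. The vectors $d\pi(Z_i)$ span the first layer $V_1$ of $\G$. So the symmetric tensor $\sum_id\pi(Z_i)\otimes d\pi(Z_i)$ is positive definite and determines an inner product on $V_1$.

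Choose an orthonormal basis $X_0',\dots,X_3'$ for this inner product with $X_1',X_2',X_3'\in\mathfrak a$. Then
$$\sum_id\pi(Z_i)^2=\sum_{j=0}^3(X_j')^2 .$$
We have $X_0'\in cX_0+\mathfrak a$ for some $c\neq0$, and $\mathfrak a$ is abelian. Therefore $X_0'$, $X_j'$, $[X_0',X_j']$, $[X_0',[X_0',X_j']]$, with $j=1,2,3$, form a basis with the same commutation relations as $X_0,X_j,W_j,Y_j$. Hence there is an automorphism $\theta$ of $\G$ with $d\theta(X_j')=X_j$ for $j=0,\dots,3$.

If $u$ is given by Theorem \ref{main}, then $u\circ\theta\circ\pi$ is a nonzero eigenfunction of $\cL$ with eigenvalue $\lambda$, and it is flat at the identity. Finally, a free nilpotent group of step $r\geq3$ with at least four generators maps onto $\G$: send four generators to $X_0,\dots,X_3$ and the others to zero. \qed

\subsection{Proof of Theorem \ref{Lp}}
We combine Doob's transform with a conformal change of the metric. Write $\rho^2=x^2+|s|^2$ and
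$$\psi=\rho^4+(1+|w|^2+|y|^2)^{1/2}.$$
The first and second Euclidean derivatives of the second summand are bounded. With all sums taken over $j=0,\dots,3$, it follows that
$$8\rho^6-C(1+\rho^4)\leq\sum_j|X_j\psi|^2\leq C(1+\rho^6),\qquad|\cL_\G\psi|\leq C(1+\rho^4).$$
Let $h=e^{\psi}$ if $p>2$, and $h=e^{-\psi}$ if $p<2$. For a sufficiently large $\lambda>0$, the real analytic function
$$q=\lambda-h^{-1}\cL_\G h=\lambda+\sum_j|X_j\psi|^2\mp\cL_\G\psi$$
satisfies $1\leq q\leq C(1+\rho^6)$.

Declare the fields $q^{-1/2}X_j$ to be orthonormal. This defines a real analytic sub-Riemannian metric of step three. It is complete, because its distance dominates the Carnot--Carath\'eodory distance of $\G$. Let $d\omega=qh^2\,dg$. The sublaplacian associated with the Dirichlet form $\int\sum_j|q^{-1/2}X_jv|^2\,d\omega$ is
$$\widetilde\cL v=-\frac1{qh^2}\sum_jX_j(h^2X_jv).$$

Take $u$ from Theorem \ref{main} with this $\lambda$ and $\kappa=\frac72$, and put $v=u/h$. Then $v$ is nonzero and flat at the origin, and
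$$-\sum_jX_j(h^2X_jv)=h\,\cL_\G u-u\,\cL_\G h=quh .$$
Thus $\widetilde\cL v=v$. For $p<\infty$,
$$\int|v|^p\,d\omega=\int|u|^p\,q\,e^{-|p-2|\psi}\,dg<\infty,$$
since $|u|\leq C\exp(C|s|^{7/2})$. For $p=\infty$ the same bound shows that $v=ue^{-\psi}$ is bounded. \qed

\section{Groups of step two}

In this section we prove Theorem \ref{threshold}(b), which shows that the step in Theorem \ref{main} is the smallest possible. The reason is that in step two the product of a harmonic function and a polynomial still satisfies Carleman's condition locally.

Let $G$ have step at most two. In exponential coordinates $(x,t)\in V_1\times V_2$ we have
$$X_j=\partial_{x_j}+\frac12\sum_{i,l}c_{ij}^l\,x_iT_l,\qquad T_l=\partial_{t_l},\qquad[X_i,X_j]=\sum_lc_{ij}^lT_l .$$

\begin{lem}\label{product}
Suppose that $\cL u=0$ near the closure of $B(3\delta)$. Let $P$ be a monomial in $(x,t)$, and let $D$ be a differential operator with smooth coefficients on $G$. Then there is a constant $C$ such that
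$$\sup_{B(\delta)}|D\cL^k(Pu)|\leq C^{k+1}(2k)!,\qquad k\geq0 .$$
\end{lem}

\begin{proof}
The fields $T_l$ are central, so $\cL T^\alpha u=0$ for every $\alpha$. Applying (P1) $|\alpha|$ times with $h=\delta/|\alpha|$, we get $\sup_{B(2\delta)}|T^\alpha u|\leq C^{|\alpha|+1}|\alpha|^{2|\alpha|}$. One more application shows that, for each fixed differential operator $D'$,
\begin{equation}\label{gevrey}
\sup_{B(\delta)}|D'T^\alpha u|\leq C^{|\alpha|+1}(2|\alpha|)! .
\end{equation}

Regard $P$ as a multiplication operator and write $\ad=[\cL,\,\cdot\,]$. Since $\cL u=0$, we have $\cL^k(Pu)=(\ad^kP)u$. The derivation $\ad$ satisfies $\ad T_l=0$ and
\begin{gather*}
\ad x_j=-2X_j,\qquad\ad X_j=-2\sum_{i,l}c_{ij}^lX_iT_l,\\
\ad t_l=-\frac12\sum_{i,j}c_{ij}^l(x_iX_j+X_jx_i).
\end{gather*}
Give the letters $x_j$ and $X_j$ weight $1$, the letters $t_l$ weight $2$, and the letters $T_l$ weight $0$. Then $\ad$ preserves the weight of a word and adds at most one letter $T_l$.

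Let $n$ be the weight of $P$. A word of weight $n$ has at most $n$ letters on which $\ad$ acts nontrivially. Hence $\ad^kP$ is a linear combination of words of weight $n$ with at most $k$ letters $T_l$, and the moduli of its coefficients sum to at most $C^k$.

In such a word, move the letters $T_l$ to the right. The only commutators that arise are $[T_l,t_l]=1$. So we obtain at most $(k+1)^n$ terms $WT^\alpha$, where $|\alpha|\leq k$ and $W$ is one of the finitely many words of weight at most $n$ in $x_j,t_l,X_j$. The lemma now follows from (\ref{gevrey}) with $D'=DW$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{threshold}(b)]
Let $\cL u=\lambda u$ on a connected open set $\Omega$, and let $u$ be flat at a point, which we may take to be $0$. Passing to the function $e^{\sqrt\lambda\,\theta}u(g)$ on $G\times\R$, we may assume that $\lambda=0$. Choose $\delta>0$ so that $\Omega$ contains the closure of $B(3\delta)$. Let $\chi\in C_c^\infty(B(\delta))$ be equal to $1$ on $B(\delta/2)$.

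For a monomial $P$, consider the smooth even function
$$m(r)=\big(\cos(r\sqrt\cL)(\chi Pu)\big)(0),\qquad r\in\R .$$
The functions $\cL^k(\chi Pu)$ and $\chi\cL^k(Pu)$ agree on $B(\delta/2)$. So (P3) gives
$$m^{(2k)}(r)=(-1)^k\big(\cos(r\sqrt\cL)(\chi\cL^k(Pu))\big)(0),\qquad|r|<\delta/2 .$$
By (P2) and Lemma \ref{product}, $|m^{(2k)}(r)|\leq C^{k+1}(2k)!$ on this interval. The odd derivatives vanish at $0$ and obey similar bounds by integration. Hence $m$ is real analytic on $(-\delta/2,\delta/2)$. Moreover $m^{(2k)}(0)=(-1)^k\cL^k(Pu)(0)=0$, because $u$ is flat at $0$. Therefore $m=0$ on $(-\delta/2,\delta/2)$.

Take $\zeta\in C_c^\infty(-\delta/2,\delta/2)$ with integral $1$, and put $\Psi(\mu)=\int\zeta(r)\cos(r\sqrt\mu)\,dr$. By (P3) and (P4),
$$(\Psi(\cL)f)(0)=\int_Gf(g)H(g)\,dg$$
for a smooth function $H$ supported in the closure of $B(\delta/2)$. Since $\Psi(0)=1$, the operator $\Psi(\cL)$ is not zero, and neither is $H$.

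Integrating $m$ against $\zeta$, we find that $\int PuH\,dg=0$ for every monomial $P$. By the Weierstrass approximation theorem, $uH=0$. Thus $u$ is zero on the nonempty open set where $H\neq0$, and Theorem \ref{bony} shows that $u=0$ on $\Omega$.
\end{proof}

\begin{rem}\label{open}
Three questions are not decided by this paper.
\begin{enumerate}[(i)]
\item The transformation in Subsection 4.3 gains nothing when $p=2$. Our examples therefore do not contradict the analogue of Theorem \ref{chernoff} with the global $L^2$ norm on a stratified group.
\item We have not determined which groups of step three have the strong unique continuation property. The construction needs four generators, and it does not apply to the Engel group.
\item We do not know whether a nonzero solution of $\cL u=0$ on a stratified group can vanish on a set of positive measure.
\end{enumerate}
\end{rem}

\end{document}
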